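\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Wrapping number and crossing number of satellite knots]
{Wrapping number and the crossing number of satellite knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K10; Secondary 57K30}
\keywords{crossing number, satellite knot, wrapping number, normal surface}

\begin{abstract}
Let $K$ be a satellite knot with companion $L$ and wrapping number $w$. An old question asks how the crossing number $c(K)$ must grow with $w$ and $c(L)$. We prove that
\[c(K)\geq\frac{w}{2\cdot10^8}\,c(L).\]
So $c(K)/c(L)$ tends to infinity with $w$, uniformly in the companion and the pattern, and the inequality $c(K)\geq c(L)$ in Kirby's problem list holds for all large wrapping numbers. We also prove that $c(K)\geq\epsilon w^2t(L)$, where $t(L)$ is the triangulation complexity of the exterior of $L$ and $\epsilon>0$ is universal.
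\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:Intro}
Let $L$ be a nontrivial knot, and let $K$ be a knot in its tubular neighborhood $N(L)$. The {\it wrapping number} $w$ is the least number of points in which a meridian disk of $N(L)$ meets $K$. When $w\geq1$, we call $K$ a satellite with companion $L$. In the obvious diagram of $K$, each crossing of $L$ gives $w^2$ crossings, and it has long been asked whether $c(K)\geq w^2c(L)$; see \cite{HTW}. The much weaker inequality $c(K)\geq c(L)$ is Problem~1.67 in \cite{Ki}.

Two kinds of general bounds are known. Freedman and He \cite{FH} proved that $c(K)\geq\omega^2(2g(L)-1)$, where $\omega$ is the winding number and $g(L)$ is the genus. This bound does not involve $c(L)$, and it gives nothing when $\omega=0$. Lackenby \cite{La2} proved that $c(K)\geq c(L)/10^{13}$. This bound does not involve $w$. When $w=1$, the knot $L$ is a connected summand of $K$, and $10^{13}$ can be replaced by $152$ \cite{La1}, and even by $16$, by the work of Qiu and Wang \cite{QW}. Sharper results exist for certain doubles and cables of adequate knots \cite{KL,KM} and for twist families \cite{BM}. For work using the braid index or the arc index, see \cite{It,Ke}.

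We consider the question whether $c(K)/c(L)$ must be large when $w$ is large, independently of $L$. As far as we know, this was not decided even for cables. Our main result gives a positive answer.

\begin{theorem}\label{thm:main}
If $K$ is a satellite with companion $L$ and wrapping number $w$, then
\[c(K)\geq\frac{w}{2\cdot10^8}\,c(L).\]
In particular, $c(K)\geq c(L)$ whenever $w\geq2\cdot10^8$.
\end{theorem}

This improves the bound in \cite{La2} for every $w$. It does not decide Problem~1.67 for small $w$, and we have not been able to replace $w$ by $w^2$ in it. We do obtain the factor $w^2$ when $c(L)$ is replaced by $t(L)$, the least number of tetrahedra in a triangulation of the exterior of $L$.

\begin{theorem}\label{thm:tetra}
There is a universal constant $\epsilon>0$ such that $c(K)\geq\epsilon w^2t(L)$ for every satellite $K$ with companion $L$ and wrapping number $w$.
\end{theorem}

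Cables of a fixed knot show that this exponent is optimal. A hyperbolic knot has volume at most $1.02\,t(L)$, and a knot is determined by its exterior up to mirror image \cite{GL}. So we have the following, which no bound in terms of $g(L)$ can give.

\begin{corollary}
For each $C$, only finitely many knots $L$ have a satellite $K$ with $c(K)\leq Cw^2$. If $L$ is hyperbolic, then $c(K)\geq\frac{\epsilon}{2}w^2\,\mathrm{vol}(S^3\setminus L)$.
\end{corollary}

The proofs use the method of \cite{La1,La2,QW}. One puts a surface into normal form with respect to a diagram, and then works only with the pieces that do not lie between parallel normal disks. We need the exact description of these pieces found by Qiu and Wang. Over an edge of the diagram there is either a single piece, with model $Z_2$, or there is one piece with model $Z_1$ and one with model $Z_3$; see \cite[Section~5]{QW}. The new point is that this count involves no loss, so the construction can be repeated $w/2$ times. Everything below is piecewise-linear.

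\vspace{8pt}

\noindent {\bf Outline of the proof.} Let $D$ be a diagram of $K$ with $n$ crossings, let $V=N(L)$, and put the torus $T=\partial V$ into normal form. Over each edge of $D$ there is exactly one piece with model $Z_2$ or $Z_3$. We call the edge {\it live} if this piece lies in $V$, and {\it dead} otherwise. Let $d$ be the number of dead edges. There are two steps.

\vspace{5pt}

\noindent {\bf Step~1.} Replace $K$ by a smaller graph in $V$.

The pieces over the live edges fit together to give a 4-valent graph in $V$. It has a diagram with at most $n-d/2$ crossings and vertices. Its wrapping number is at least $w-2$, because a connected graph with $v$ trivalent vertices, and none of higher valence, has at most $v+2$ leaves. We call this replacement {\it peeling}. For example, if $K$ runs along a ribbon in $w$ parallel strands, then peeling removes the two outer strands.

\vspace{5pt}

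\noindent {\bf Step~2.} Use the dead edges to draw $L$.

The nonparallel pieces outside $V$ all lie near dead edges. So we can find curves in $T$ which generate its homology and have $O(d)$ crossings, unless we directly find such a longitude. From this we will deduce that $c(L)=O(d)$.

\vspace{5pt}

Both steps apply to 4-valent graphs as well as to knots. We can therefore peel $\lfloor w/2\rfloor$ times, and each time the size of the diagram drops by a definite multiple of $c(L)$. This gives Theorem~\ref{thm:main}. For Theorem~\ref{thm:tetra}, we first cut $D$ along $O(n/w)$ edges into parts which are too small to contain an essential curve of $T$. At some stage of the peeling, only $O(n/w^2)$ of these edges are dead.

\vspace{8pt}

\noindent {\bf Organization.} Section~\ref{sec:graphs} extends the wrapping number to graphs and to several tori. Section~\ref{sec:normal} describes the normal form. Step~1 is carried out in Section~\ref{sec:peel}, and the curves of Step~2 are constructed in Section~\ref{sec:curves}. Theorems~\ref{thm:main} and \ref{thm:tetra} are proved in Sections~\ref{sec:cross} and \ref{sec:tetra}, respectively.

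\section{Companion systems and wrapping numbers of graphs}\label{sec:graphs}
In this section, we introduce the objects to which peeling applies.

\begin{definition}
An {\it even graph} is a compact 1-dimensional polyhedron $Z\subset S^3$, possibly empty, in which every point has valence $2$ or $4$. The points of valence $4$ are its {\it vertices}. The crossings and vertices in a diagram of $Z$ are called {\it nodes}.

A {\it companion system} for $Z$ is a union $X=X_1\cup\cdots\cup X_m\subset S^3\setminus Z$ of pairwise disjoint exteriors of nontrivial knots $L_1,\ldots,L_m$, where $m\geq1$. We write $T_i=\partial X_i$ and $T=\partial X$, and we let $V$ be the closure of $S^3\setminus X$. The {\it wrapping number} $w(Z,X)$ is the minimum of $|\Delta\cap Z|$ over all compressing disks $\Delta$ of $T$ which are transverse to $Z$ and miss its vertices.
\end{definition}

Compressing disks exist, and they all lie in $V$. If $w(Z,X)\geq1$, then $T$ is incompressible in $S^3\setminus Z$. Since $Z$ is a cycle modulo $2$, a sphere in general position meets it in an even number of points.

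We will use the following surgery. If a disk or sphere meets a torus $T'\subset S^3\setminus Z$ in circles which are inessential in $T'$, then one of them bounds an innermost disk in $T'$. Surgery along this disk removes the circle and creates no intersection with $Z$.

\begin{proposition}\label{pro:prime}
Let $K$ be a satellite with companion $L$ and wrapping number $w$. Then $K$ has a companion system $X$ such that $L_1,\ldots,L_m$ are the prime summands of $L$ and $w(K,X)\geq w$.
\end{proposition}

\begin{proof}
If $L$ is prime, take its exterior. Otherwise, the exterior of $L$ is the union of the exteriors $X_i$ of its prime summands and a composing space, which has incompressible boundary. Let $\Delta$ be a compressing disk of $T$. After surgeries, it meets $\partial N(L)$ only in essential circles. There is at least one, since $\Delta$ cannot lie in the composing space. An innermost one in $\Delta$ bounds a meridian disk of $N(L)$, which meets $K$ at least $w$ times.
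\end{proof}

\begin{proposition}\label{pro:split}
Assume that $Z$ is split and $w(Z,X)\geq1$. Then there is a splitting sphere disjoint from $X$. If $Z^*$ and $X^*\neq\emptyset$ are the parts of $Z$ and $X$ on one side of it, then $w(Z^*,X^*)\geq w(Z,X)$.
\end{proposition}

\begin{proof}
Since $T$ is incompressible in $S^3\setminus Z$, surgeries give a splitting sphere disjoint from $T$. It does not lie in $X$, because each $X_i$ is irreducible. A compressing disk of $\partial X^*$ can be isotoped off the ball on the other side of the sphere, without changing its intersection with $Z^*$.
\end{proof}

\begin{proposition}\label{pro:sphere}
If a sphere in general position meets $Z$ in fewer than $w(Z,X)$ points, then it meets $T$ only in circles which are inessential in $T$.
\end{proposition}

\begin{proof}
Otherwise, take an essential circle which is innermost in the sphere among the essential ones. Surgeries turn the disk that it bounds into a compressing disk with fewer than $w(Z,X)$ points of $Z$.
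\end{proof}

\section{Cell structure and normal tori}\label{sec:normal}
In this section and the next two, $Z$ is a nonsplit even graph, $X$ is a companion system with $w(Z,X)\geq2$, and $D$ is a diagram of $Z$ in a 2-sphere $S_0$, with $n$ nodes. Then $D$ is connected, and $n\geq1$ because $Z$ is not the unknot. So $D$ has $2n$ edges. We put $T$ into normal form and describe it near each edge and each node.

We regard $S^3$ as $S_0\times\mathbb{R}$ together with two poles $\pm\infty$. The dual graph of $D$ cuts $S_0$ into $n$ squares. We call the product of $\mathbb{R}$ with a dual vertex, a dual edge, or a square a {\it post}, a {\it wall}, or a {\it column}, respectively. Each edge $e$ of $D$ passes through one wall, which meets $Z$ in one point $p_e$. Some sides or corners of a square may be identified, and statements about a column always refer to the column before the identification.

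The vertical line over a node is the {\it axis} of its column. The four vertical strips which lie over $D$ and join the axis to the walls are the {\it curtains}. They cut the column into four {\it blocks}. They cut each wall into two {\it half-walls} along its {\it midline}, the vertical line through $p_e$.

We replace each vertex of $Z$ by a crossing, together with the vertical segment joining its two strands. The result $\widehat Z$ has the same exterior as $Z$. Now every column contains an upper strand and a lower strand. They meet the axis in points $A_+$ and $A_-$, which cut it into an upper, a middle, and a lower segment.

We call the pieces into which $\widehat Z$ cuts the posts, midlines, and axes the {\it lines}. Isotope $T$ in $S^3\setminus\widehat Z$ so that it misses the poles and its {\it weight}, the number of its intersections with the lines, is minimal.

If the two half-strands in a block are collapsed to points, then the block becomes a tetrahedron with vertices $\pm\infty$ and $A_\pm$, in which two edges are widened to bigons. This is the usual decomposition into four tetrahedra per crossing; see \cite{We}. Since $S^3\setminus\widehat Z$ is irreducible and $T$ is incompressible, the standard normalization \cite{Ma} lets us assume that $T$ meets each block in normal triangles and quadrilaterals. Table~\ref{tab:disks} lists the seven types, with the names used in \cite[Section~4]{QW}. In each block, at most one of $x$, $y$, $z$ is nonzero.

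\begin{table}[h]
\caption{The normal disks in a block.}\label{tab:disks}
\centerline{
\begin{tabular}{l|l|l|l|l}
Type & Number & Cuts off & Segments of the axis met & Meets the post\\ \hline
$\mathrm{I}_+$ & $x_+$ & $+\infty$ & upper & yes\\
$\mathrm{I}_-$ & $x_-$ & $-\infty$ & lower & yes\\
$\mathrm{II}_+$ & $y_+$ & $A_+$ & upper, middle & no\\
$\mathrm{II}_-$ & $y_-$ & $A_-$ & middle, lower & no\\
$\mathrm{I}$ & $x$ & $+\infty$, $A_+$ & middle & yes\\
$\mathrm{II}$ & $y$ & $A_+$, $A_-$ & upper, lower & no\\
$\mathrm{III}$ & $z$ & $+\infty$, $A_-$ & all three & yes
\end{tabular}}
\end{table}

A {\it turn} is an arc of $T$ in a half-wall with both ends on the midline, or in a curtain with both ends on the axis. For a given block, the numbers of turns are as follows.

(T1) The half-wall met by the upper strand has $y_++y$ turns, and the one met by the lower strand has $y_-+y$ turns. They go around the point $p_e$ of that wall.

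(T2) The curtain containing the lower strand has $y_++z$ turns, around $A_+$. The curtain containing the upper strand has $y_-+z$ turns, around $A_-$.

No circle in $T$ bounds a disk in $V$ which meets $Z$ transversely in exactly one point. For an essential circle this follows from $w(Z,X)\geq2$, and for an inessential one it follows from parity. Looking at innermost turns, we get a third fact.

(T3) Of the two halves of a wall, at most one contains turns. Of two opposite curtains in a column, at most one contains turns.

Fix $H$ so that $T\cup\widehat Z\subset S_0\times(-H,H)$, and let $B_\pm$ be the two balls bounded by $S_0\times\{\pm H\}$ around the poles. We cut off all posts, walls, and columns at height $\pm H$.

\subsection{The walls}
By (T3), $T$ meets the wall of $e$ in some arcs joining its two sides, and possibly some nested arcs which go around $p_e$ and have all their ends on one side. We call the latter {\it folds}. The arcs cut the wall into disks, called {\it regions}. The {\it valence} of a region is the number of its sides that lie in posts.

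\begin{definition}\label{def:q}
If the wall of $e$ has no folds, let $q_e=p_e$. Otherwise, let $q_e$ be a point in the region just outside the outermost fold. We call $e$ {\it live} if $q_e\in V$, and {\it dead} if $q_e\in X$. Let $d_i$ be the number of edges with $q_e\in X_i$, and let $d=d_1+\cdots+d_m$.
\end{definition}

If there are folds, then the regions of $p_e$ and $q_e$ have valences $1$ and $3$. They are the sections of the $Z_1$-piece and the $Z_3$-piece in \cite{QW}. All other regions have valence $2$. So in every case, a region $\Omega$ in the wall of $e$ satisfies
\begin{equation}\label{eq:val}
\mathrm{val}(\Omega)=2-|\Omega\cap\{p_e\}|+|\Omega\cap\{q_e\}|.
\end{equation}

\subsection{The columns}
We use compass directions in a column, with the upper strand running from west to east. The blocks are NW, NE, SW, SE, and the four points $q_e$ are $q_N$, $q_S$, $q_W$, $q_E$. By (T3), we can choose the directions so that the south and west curtains have no turns. Let the north and east curtains have $a$ and $b$ turns, and let $T$ meet the middle segment of the axis $h$ times. Then $h=x+y_++y_-+z$ in each block, and (T2) gives
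\begin{equation}\label{eq:blocks}
\begin{array}{lllll}
\mathrm{SW}:& y_+=0,& y_-=0,& x=h,& z=0;\\
\mathrm{NW}:& y_+=a,& y_-=0,& x=h-a,& z=0;\\
\mathrm{SE}:& y_+=0,& y_-=b,& x=h-b,& z=0;\\
\mathrm{NE}:& y_+=a-z,& y_-=b-z,& x=h-a-b+z.&
\end{array}
\end{equation}
By (T1) and (T3), two adjacent blocks cannot both contain $\mathrm{II}$-disks. We call the column {\it exceptional} if $h=0$ and two opposite blocks contain $\mathrm{II}$-disks. Otherwise, we call it {\it ordinary}.

\begin{proposition}\label{pro:disks}
The surface $T$ meets an ordinary column in disks.
\end{proposition}

\begin{proof}
A $\mathrm{II}$-disk meets the union of the curtains in two arcs, and every other normal disk meets it in one arc. So the part of $T$ in the column is homotopy equivalent to a graph, with a vertex for each point of $T$ on the axis, and an edge for each turn in a curtain and for each $\mathrm{II}$-disk. We show that this graph has no cycles.

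If $h=0$, then $a=b=0$. So all edges come from the $\mathrm{II}$-disks in one block, and they are disjoint. Now let $h>0$. Label the vertices upward by consecutive half-integers, so that the labels in the middle segment are those between $0$ and $h$. A turn in the north curtain joins $j$ to $2h-j$, and a turn in the east curtain joins $j$ to $-j$. In a block with $y>0$ we have $y_++y_-=h$, so a $\mathrm{II}$-disk joins $j$ to $2y_+-j$.

The block SW has no $\mathrm{II}$-disks, because $x=h$. If NE has $\mathrm{II}$-disks, then NW and SE have none, and each of these disks gives an isolated edge. By \eqref{eq:blocks}, any other edge either lies in a disk of NW and joins some $j$ to $2h-j$, or lies in a disk of SE and joins some $j$ to $-j$. A vertex meets at most one edge of each kind. So a cycle would give a periodic point of the translation by $2h$, which is impossible.
\end{proof}

\begin{proposition}\label{pro:shadow}
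In any column, two of the four points $q_e$ are joined by an arc $\sigma$ which lies in the walls and misses $T$, and which either crosses exactly one post, or crosses exactly two posts and joins opposite walls.
\end{proposition}

\begin{proof}
If some block contains a $\mathrm{II}$-disk, then both its half-walls contain turns. The segment of its post between the $\mathrm{I}_+$-disks and the $\mathrm{I}_-$-disks is then a side of the region of $q_e$ in both walls. This gives $\sigma$.

Assume that there are no $\mathrm{II}$-disks. Let $s$ be the segment of the post of NW directly below the $\mathrm{I}_+$-disks. Any turns of the west wall lie in NW, and there the $\mathrm{I}_+$-disks pass above them, while the $\mathrm{I}$-disks and $\mathrm{I}_-$-disks pass below. So $s$ is a side of the region of $q_W$.

In the north wall, $s$ is separated from $p_e$ by the $h-a$ arcs coming from the $\mathrm{I}$-disks of NW. By \eqref{eq:blocks}, the lowest $b-z$ of them are folds, and the other $x$ continue into the $\mathrm{I}$-disks of NE. Here $x$ and $z$ refer to NE. If $x=0$, then $s$ is a side of the region of $q_N$, and we are done. If $x>0$, then $z=0$, and the region at $s$ crosses the north wall and ends on the post of NE, directly below the $\mathrm{I}_+$-disks. As for the west wall, this segment is a side of the region of $q_E$.
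\end{proof}

\section{Peeling}\label{sec:peel}
In this section, we carry out Step~1. We keep the notation of Section~\ref{sec:normal}.

\begin{theorem}\label{thm:peel}
There is an even graph $Z'$ in the interior of $V$ such that

(1) $Z'$ has a diagram $D'$ obtained from $D$ by deleting the dead edges and, at each node, joining the remaining ends by a crossing, by a vertex, or by disjoint arcs;

(2) $w(Z',X)\geq w(Z,X)-2$.\\
In particular, $D'$ has at most $n-d/2$ nodes.
\end{theorem}

\begin{proof}
The last assertion follows from (1), since the live edges have $4n-2d$ ends and each node of $D'$ uses four. The rest of the proof has three steps.

\vspace{5pt}

\noindent {\bf Step 1.} We construct a spine $P$ of $V$.

By Proposition~\ref{pro:disks}, $T$ cuts each ordinary column into 3-balls, which we call {\it pieces}. In an exceptional column, two opposite blocks contain only $\mathrm{I}_\pm$-disks. The vertical diagonal through their posts meets $T$ in arcs from post to post, and it cuts the column into two halves, each of which meets $T$ in disks. We use the resulting 3-balls as pieces, except that we glue together the two which meet in the region of the diagonal containing $A_\pm$. We count the other regions of the diagonal as regions of valence $2$.

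Let $V_0$ be $V$ minus the interiors of $B_\pm$. It is now cut into 3-balls, along disks (the regions) which meet in arcs (segments of posts). Let $P$ be the dual 2-complex. It has a vertex in each piece, an edge through each region, and a 2-cell across each segment, and it meets each piece in a cone. Then $V_0$ is a regular neighborhood of $P$. So $V\setminus P$ consists of a collar of $T$ and at most two open balls. The number of sheets of $P$ along an edge is the valence of its region.

Let $Z^\circ$ be the union of the edges of $P$ whose regions contain some $p_e$. Let $Z'$ be the union of those whose regions contain some $q_e$. By shrinking the pieces toward their cone points, we can isotope $Z$ in $V$ so that it agrees with $Z^\circ$ outside arbitrarily small balls around the vertices of $P$. Hence every compressing disk $\Delta$ in general position with respect to $P$ satisfies
\begin{equation}\label{eq:circ}
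|\Delta\cap Z^\circ|\geq w(Z,X).
\end{equation}

\vspace{5pt}

\noindent {\bf Step 2.} We prove (1).

The link of a vertex of $P$ is a graph, so it has an even number of vertices of odd valence. Each piece contains an even number of the points $p_e$, since each strand of a column stays in one piece. By \eqref{eq:val}, each piece contains an even number of the points $q_e$. So $Z'$ is an even graph. It meets the wall of each live edge once, and it misses the other walls.

Consider an ordinary column which meets $Z'$. If $Z'$ meets only one of its pieces, then it is a cone in the column, because the piece is cut off by disks. So it is an unknotted arc or a single vertex, and it can be drawn without crossings. Otherwise, $Z'$ meets the column in two unknotted arcs which are separated by a disk of $T$. The boundary of this disk misses the arc $\sigma$ of Proposition~\ref{pro:shadow}. So the two arcs form the trivial tangle in which one string is parallel to $\sigma$. This tangle has a diagram with no crossing if $\sigma$ crosses one post, and with one crossing if $\sigma$ crosses two.

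In an exceptional column, $Z'$ meets each half in at most one unknotted arc, joining the two walls of that half. So no crossing is needed.

\vspace{5pt}

\noindent {\bf Step 3.} We prove (2).

Among the compressing disks $\Delta$ in general position with $|\Delta\cap Z'|=w(Z',X)$, choose one so that the graph $\Delta\cap P$ has the fewest components. This graph is nonempty. Let $N$ be a thin regular neighborhood of $P$.

Each component of $\Delta\setminus N$ is $\pi_1$-injective in $V\setminus N$. Otherwise, the loop theorem gives a disk in $V\setminus N$ which can replace a subdisk of $\Delta$ that meets $P$, contrary to our choice. So each component is a disk or an annulus, and the one containing $\partial\Delta$ is an annulus. Take an innermost annulus, and let $\Delta_0\subset\Delta$ be the disk that it surrounds. Since all components of $\Delta_0\setminus N$ are disks, the graph $\Gamma=\Delta_0\cap P$ is connected.

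The circle $\partial\Delta_0$ is essential in a torus of $\partial N$. Join it to $T$ by a vertical annulus in the collar between $\partial N$ and $T$. The disks of $\Delta_0\setminus N$ in this collar are parallel to disks in $\partial N$ which miss $\partial\Delta_0$, so they can be isotoped off the annulus. We obtain a compressing disk which meets $P$ exactly in $\Gamma$.

The vertices of $\Gamma$ are its intersections with the edges of $P$. By \eqref{eq:val},
\[1\geq\chi(\Gamma)=\sum_{v}\Big(1-\frac{\mathrm{val}(v)}{2}\Big)
=\frac{|\Gamma\cap Z^\circ|-|\Gamma\cap Z'|}{2}.\]
With \eqref{eq:circ}, this gives $w(Z,X)\leq|\Gamma\cap Z'|+2\leq w(Z',X)+2$.
\end{proof}

\section{Parallel pieces and curves in the companion tori}\label{sec:curves}
In this section, we find curves in $T_i$ whose crossing numbers are bounded in terms of $d_i$. As in \cite{La2,QW}, we choose them to avoid the parallel pieces. Here we work with blocks instead of columns.

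Let $X_i^0$ be $X_i$ minus the interiors of $B_\pm$, and regard $\partial B_\pm$ as normal spheres. Since $X_i^0$ misses $\widehat Z$, it meets the faces of the blocks in rectangles and {\it hexagons}. A hexagon is the central part of a triangular face, so each half-wall or curtain contains at most one. A component of the intersection of $X_i^0$ with a block either lies between two parallel normal disks, or has two or four hexagons in its boundary.

\begin{proposition}\label{pro:hex}
There are at most $3d_i$ hexagons in $X_i^0$.
\end{proposition}

\begin{proof}
If a half-wall or curtain has no turns, then its central part touches $\widehat Z$ and lies in $V$. If a half-wall has turns, then its central part lies in the region of $q_e$. So exactly $d_i$ hexagons lie in half-walls, and none lies in a south or west curtain. If there is one in a north curtain, then the block NW has a second hexagon, which must lie in a half-wall. The same holds for an east curtain and the block SE. Each half-wall borders two blocks, so at most $2d_i$ hexagons lie in curtains.
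\end{proof}

Three sides of each hexagon are normal arcs in $\partial X_i^0$. Let $G\subset\partial X_i^0$ be the graph dual to these arcs. It has an edge across each of them, and a vertex in each adjacent normal disk. Let $G_i=G\cap T_i$.

The faces of the blocks cut $X_i^0$ into 3-balls, and the dual 2-complex is a surface except along the edges dual to hexagons. The part of $X_i^0$ away from these edges is therefore an $I$-bundle $\mathcal{B}$ over a compact surface. Its horizontal boundary is the complement in $\partial X_i^0$ of a thin neighborhood of $G$. Every segment of a line in $X_i^0$ is a fiber, and every component of $\mathcal{B}$ contains such a segment.

A {\it longitude} is a simple closed curve in $T_i$ which has winding number one in the solid torus bounded by $T_i$. It has the knot type of $L_i$. A {\it spine} of $T_i$ is a theta graph or a figure eight graph whose complement is a disk.

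\begin{proposition}\label{pro:spine}
If $L_i$ is prime, then $G_i$ contains a longitude or a spine.
\end{proposition}

\begin{proof}
We will show that every essential simple closed curve $\gamma\subset T_i\setminus G_i$ is a longitude. This suffices. Indeed, $G_i$ then meets every meridian, so it contains an essential cycle. If some $\gamma$ exists, then this cycle is parallel to it. If none exists, then $G_i$ contains a spine.

Let $F$ be the component of the horizontal boundary of $\mathcal{B}$ which contains $\gamma$, and let $F_0$ be the base of that component of $\mathcal{B}$.

Suppose that $F$ has genus one. Since $\partial X_i^0$ has no second such subsurface disjoint from $F$, the bundle is twisted and $F_0$ is nonorientable. The components of $T_i\setminus F$ are disks. Join each boundary circle of the zero section to one of these disks along the fibers. This gives a closed nonorientable surface embedded in $S^3$, which is impossible.

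So $F$ is planar, and one of its boundary circles is parallel to $\gamma$. Let $A$ be the vertical annulus over a curve in $F_0$ parallel to the corresponding circle of $\partial F_0$. We choose it disjoint from the lines. Since $T_i$ is incompressible in $X_i$, both circles of $\partial A$ are essential in $T_i$ and parallel to $\gamma$.

Suppose that $A$ is parallel in $X_i$ to an annulus $A_0\subset T_i$. By sliding the curve in $F_0$, we can arrange that the product region between $A$ and $A_0$ contains a fiber which lies in a line. Then $A_0$ has positive weight. Replacing $A_0$ by $A$ is an isotopy of $T$ in $S^3\setminus\widehat Z$ which reduces the weight, a contradiction. This is the annular simplification of \cite{La1}.

So $A$ is essential. An essential annulus in the exterior of a prime knot is a cabling annulus \cite[Chapter~15]{BZ}, and its boundary circles are longitudes.
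\end{proof}

We say that a simple closed curve has {\it multiplicity at most $k$} along a graph in a torus if it lies in a regular neighborhood of the graph and runs along each edge at most $k$ times.

\begin{proposition}\label{pro:count}
If $\lambda\subset T_i$ has multiplicity at most $k\geq1$ along $G_i$, then $c(\lambda)\leq189k^2d_i$.
\end{proposition}

\begin{proof}
By Proposition~\ref{pro:hex}, the faces of the blocks cut $\lambda$ into at most $9kd_i$ arcs. A block has at most four hexagons, so it contains $s\leq6k$ of these arcs. We draw them with at most $3s(s+1)\leq21ks$ crossings, and the result follows by summing over the blocks.

By the description of the turns, we can assume that the boundary of each normal disk meets each vertical line in at most three points. Use coordinates $(\phi,t,\rho)$ on a collar of the vertical boundary of the block, where $\phi$ goes around the block, $t$ is the height, and $\rho$ is the depth. We can assume that the normal disks are products in the $\rho$-direction there, and that the ends of the arcs have distinct values of $\phi$.

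Each arc is parallel in its disk to a path in the boundary of the disk, and we can choose these paths to be nested or disjoint. Number the arcs so that inner paths come first, and take depths $\rho_1<\cdots<\rho_s$. Within $T_i$, isotope the $j$-th arc to a copy of its path at depth $\rho_j+\eta t$, where $\eta$ is small, together with two legs in the $\rho$-direction.

Now project to the coordinates $(\phi,\rho)$. The copies of the paths have disjoint embedded images, and so do the legs. Each leg of the $j$-th arc crosses only the first $j$ paths, each at most three times. So there are at most $\sum_j6j=3s(s+1)$ crossings.
\end{proof}

\section{Estimation of the crossing number of the companion}\label{sec:cross}
In this section, we prove Theorem~\ref{thm:main}. A spine need not contain a longitude, so we first bound an auxiliary invariant.

\begin{definition}
For a nontrivial prime knot $J$, let $\theta(J)$ be the least integer $\theta\geq0$ with one of the following properties: either $c(J)\leq\theta$, or $\partial N(J)$ has a spine along which every curve of multiplicity at most $k$ has crossing number at most $k^2\theta$, for all $k\geq1$.
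\end{definition}

\begin{proposition}\label{pro:induct}
Let $Z$ be an even graph which has a diagram with $n$ nodes. Let $X$ be a companion system with all $L_i$ prime and $w(Z,X)\geq w\geq0$. Then
\[\lfloor w/2\rfloor\sum_i\theta(L_i)\leq378\,n.\]
\end{proposition}

\begin{proof}
We use induction on $w$, and for fixed $w$ on the number of components of $Z$. There is nothing to prove if $w\leq1$, so let $w\geq2$. If $Z$ is split, then we add the inequalities for the two sides of the sphere in Proposition~\ref{pro:split}, omitting a side which misses $X$.

If $Z$ is nonsplit, then Propositions~\ref{pro:spine} and \ref{pro:count} give $\sum_i\theta(L_i)\leq189\,d$. By Theorem~\ref{thm:peel} and induction,
\[(\lfloor w/2\rfloor-1)\sum_i\theta(L_i)\leq378(n-d/2).\]
The sum of these two inequalities is the required one.
\end{proof}

Next we apply this bound to the cycles of the spine itself.

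\begin{proposition}\label{pro:theta}
Every nontrivial prime knot $J$ satisfies $c(J)\leq378^2\,\theta(J)$.
\end{proposition}

\begin{proof}
Let $\theta=\theta(J)$. We can assume that $c(J)>\theta$, so there is a spine as in the definition. Regard a figure eight as a theta graph with one edge contracted. Then we can write the classes of the three cycles as $\alpha$, $\beta$, $\alpha+\beta$, where $\alpha$ and $\beta$ have winding numbers $0\leq u\leq v$ in $N(J)$. A primitive class $r\alpha+s\beta$ is represented by a simple closed curve which runs $|r|$, $|s|$, and $|r-s|$ times along the three edges.

The integers $u$ and $v$ are coprime. Neither is $1$, because $c(J)>\theta$. So $2\leq u<v$. Let $p=u+v$. The cycle $\alpha+\beta$ is a satellite of $J$ with wrapping number at least $p$ and crossing number at most $\theta$. In particular, $\theta>0$. Proposition~\ref{pro:induct} gives $\lfloor p/2\rfloor\theta\leq378\,\theta$, so $\lfloor p/2\rfloor\leq378$.

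Choose integers with $ru+sv=1$ and $|r|\leq v/2$. Then $|s|\leq u/2+1/3$, and hence $|s|\leq u/2$. So $r\alpha+s\beta$ is a longitude of multiplicity at most $|r|+|s|\leq\lfloor p/2\rfloor\leq378$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $w=1$, then $L$ is a connected summand of $K$, and $c(K)>c(L)/16$ by \cite[Theorem~1.1]{QW}. Let $w\geq2$, so that $\lfloor w/2\rfloor\geq w/3$. By Propositions~\ref{pro:prime}, \ref{pro:induct}, and \ref{pro:theta},
\[c(L)\leq\sum_ic(L_i)\leq378^2\sum_i\theta(L_i)\leq\frac{3\cdot378^3}{w}\,c(K).\]
Since $3\cdot378^3<2\cdot10^8$, the theorem follows.
\end{proof}

\section{Estimation of the number of tetrahedra}\label{sec:tetra}
In this section, we prove Theorem~\ref{thm:tetra}. All constants in $O(\cdot)$ are universal. We first record a consequence of the planar separator theorem.

\begin{proposition}\label{pro:classes}
There is a constant $C_0$ with the following property. For any 4-valent plane graph with $n$ vertices and any integer $r\geq1$, the vertices can be divided into linearly ordered classes so that

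(1) at most $C_0n/\sqrt r$ edges join different classes;

(2) for each initial segment of a class, at most $C_0\sqrt r$ edges have exactly one end in it.
\end{proposition}

\begin{proof}
If $n\leq r$, take one class. Otherwise, by \cite{Fr}, the edges can be divided into $O(n/r)$ subgraphs, each having $O(r)$ vertices, of which $O(\sqrt r)$ also belong to other subgraphs. Assign each vertex to one subgraph containing it. Then $O(\sqrt r)$ edges leave each class, which gives (1).

By \cite{LT}, one can delete at most $\sqrt{8s}$ vertices from a planar graph with $s$ vertices, so that the rest falls into two nonadjacent parts with at most $2s/3$ vertices each. Order a class by listing the first part, the deleted vertices, and the second part, and order the parts recursively. Summing a geometric series gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tetra}]
Since $t(L)=O(c(L))$, Theorem~\ref{thm:main} lets us assume that $w$ is larger than any fixed constant. Let $X$ be the exterior of $L$, regarded as a companion system with one torus $T$. Let $D$ be a diagram of $K$ with $n=c(K)$ crossings. There are three steps.

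\vspace{5pt}

\noindent {\bf Step 1.} We choose a stage of the peeling.

Apply Proposition~\ref{pro:classes} to $D$, with $r=\lfloor(w/4C_0)^2\rfloor$. Call an edge a {\it cut edge} if it joins different classes. There are $O(n/w)$ cut edges.

Starting from $K$, apply Theorem~\ref{thm:peel} repeatedly, each time using Proposition~\ref{pro:split} to discard split parts. The nodes of each new diagram are among those of $D$, so they inherit the classes and the orders. Each new edge is a path of live edges of the previous diagram, and different new edges use different live edges. So property (2) persists, and the number of cut edges drops at least by the number of dead cut edges.

During the first $\lfloor w/4\rfloor+1$ stages the wrapping number is at least $w/2$. At one of them, the number $\mu$ of dead cut edges is $O(n/w^2)$. From now on, $Z$, $D$, and the normal torus $T$ refer to this stage. We will show that $t(L)=O(\mu)$.

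Thicken the walls and posts, so that $S_0$ is divided into a square for each node, a band for each edge, and a disk for each face of $D$. The torus $T$ is a product over each band and each face disk. Let $U\subset S_0$ be the union of all the squares and the bands of the edges which are not cut edges.

\vspace{5pt}

\noindent {\bf Step 2.} We show that every closed curve of $T$ over $U$ is null-homologous in $T$.

The argument is the one in \cite[Lemma~2.3]{Pa}. Build the part of $U$ which belongs to one class by adding the squares in order. After each square, add the bands joining it to itself or to earlier squares, one at a time. When adding a band $R$ to the part $U'$ already built, interpolate by the sets
\[W=(U'\times\mathbb{R})\cup(R\times(-\infty,t]).\]
At every moment, the frontier of the current set is a union of annuli and at most one pair of pants. It meets $Z$ at most $w/4+4<w/2$ times, and it can be capped off in $B_\pm$ to give disjoint spheres. By Proposition~\ref{pro:sphere}, for generic $t$ all circles of $\partial(T\cap W)$ are inessential in $T$. So the image of $H_1(T\cap W)$ in $H_1(T)$ has rank $0$ or $2$.

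Adding a square adds new components which are disks or annuli, and this does not change the rank. In the wall of $R$, we can assume that the height is monotone on each arc of $T$, and that the lowest points of the arcs have distinct heights. Then, as $t$ increases, 1-handles are attached to $T\cap W$ one at a time, and each raises the rank by at most $1$. So the rank stays $0$.

\vspace{5pt}

\noindent {\bf Step 3.} We rebuild $X$ from its part over $S_0\setminus U$.

Let $X^0$ be $X$ minus the interiors of $B_\pm$, and let $F=X^0\cap(\partial U\times\mathbb{R})$. This is a planar surface. By Step~2, the circles of $\partial F$ are inessential in $\partial X^0$, and the genus one component $T_*$ of $T\setminus\partial F$ does not lie over $U$. Let $M$ be the component of $X^0$ cut along $F$ which contains $T_*$.

The circles of $\partial F$ bound disjoint disks in an external collar of $\partial X^0$. Use them to attach a 2-handle to $M$ along each circle of $\partial F$ in $\partial M$. The result is embedded in a copy of $X$. Its boundary consists of a boundary parallel torus and some spheres. Since $X$ is irreducible, filling these spheres with balls gives a manifold homeomorphic to $X$.

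The manifold $M$ lies over the face disks and the bands of the cut edges. A region in $X$ has valence $2$ unless it contains some $q_e$. So $M$ is a union of at most $\mu$ hexagonal prisms, coming from dead cut edges, and an $I$-bundle which meets each prism in three rectangles. A component of $F$ in $\partial M$ which misses the prisms is a vertical annulus of this bundle. The two 2-handles and the ball attached there form a copy of $D^2\times I$, which we add to the bundle.

Let $B$ be the base of the enlarged bundle. Every circle of $\partial B$ now meets a prism. There is at least one prism. Otherwise we would have an $I$-bundle in $S^3$ over a closed surface, with exactly one torus in its boundary, and its zero section would be a Klein bottle. So $B$ has no closed components, at most $3\mu$ boundary circles, and at most $6\mu$ corners. The horizontal boundary of the original bundle lies in $\partial X^0$, which has total genus one. So $-\chi(B)=O(\mu)$, and $B$ can be triangulated with $O(\mu)$ triangles, with its corners among the vertices.

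Hence the union of the prisms and the enlarged bundle has a triangulation with $O(\mu)$ tetrahedra, in which the remaining circles of $\partial F$ consist of edges. Attaching the remaining 2-handles and coning off the boundary spheres adds $O(\mu)$ tetrahedra. Therefore $t(L)=O(\mu)=O(c(K)/w^2)$.
\end{proof}

\end{document}
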